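\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\providecommand{\set}[1]{\{#1\}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[The critical exponent for non-divergence form operators]
{On the critical exponent in $W^{2,p}$, $C^2$, and weak type estimates for non-divergence form elliptic operators}
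\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension and for every ellipticity ratio, we find all $p\in(1,2]$ for which the Calder\'on--Zygmund estimate holds for non-divergence form operators with measurable coefficients.
The condition is $p>p_*$, where $p_*$ is a zero of a Krawtchouk polynomial, and a restricted weak type estimate holds at $p_*$.
We also show that the Dini condition on the $L^p$-mean oscillation of the data guarantees $C^2$ regularity for concave fully nonlinear equations if and only if $p>p_*$.
In particular, the $L^1$ theorem of Dong and Kim \cite{DK17} fails for Bellman equations.
The same exponent governs the integrability of adjoint solutions and the existence of pathological solutions of Serrin's type.
\end{abstract}
\maketitle

\section{Introduction and main results}
We consider the operator
\[
\cL u=\tr(A(x)D^2u)=\sum_{i,j=1}^d a^{ij}(x)D_{ij}u
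\]
in $\bR^d$, $d\ge2$. The matrix $A$ is measurable and, for some $K>1$, takes its values in
\[
\cA_K=\set{A\in\Sym(d): I\le A\le KI}.
\]
If $A$ is constant, then the Calder\'on--Zygmund estimate
\begin{equation}\label{eq-cz}
\norm{D^2u}_{L^p(\bR^d)}\le C\norm{\cL u}_{L^p(\bR^d)},\quad\forall u\in C_c^\infty(\bR^d),
\end{equation}
holds for $1<p<\infty$, and a weak type estimate holds for $p=1$.
Dong and Kim \cite{DK17} used this endpoint to prove that solutions of $\cL u=g$ are $C^2$ when the $L^1$-mean oscillations of $A$ and $g$ satisfy the Dini condition.
For such coefficients they also showed that adjoint solutions are continuous and that $W^{2,1}$ solutions are regular.

What takes the place of the exponent $1$ when $A$ is only measurable?
The question is also a nonlinear one, because the difference of two solutions of a Bellman equation satisfies an equation with measurable coefficients.
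In the plane, quasiconformal methods give the sharp lower endpoint $2K/(K+1)$ for \eqref{eq-cz}; see \cite{AIS01,AIM06,AFS08} and the recent paper \cite{MTY26}.
For $d\ge3$, the estimate fails in general \cite{Ur67}.
It holds for $p$ near $2$ under the Cordes condition
\begin{equation}\label{eq-cordes}
\inf_x\,(\tr A(x))^2/\abs{A(x)}^2>d-1,
\end{equation}
where $\abs{\cdot}$ is the Hilbert--Schmidt norm \cite{Co61,Ta65,Ca67}.
To our knowledge, the lower endpoint of the admissible range has not been determined for any $d\ge3$.
We show that it is the following number.

\begin{definition}
For $b>0$ and $0\le m\le d$, let
\[
k_m(x;b)=\sum_{l=0}^m\binom ml(-1-b)^l\,\frac{x(x-1)\cdots(x-l+1)}{d(d-1)\cdots(d-l+1)}
\]
be the Krawtchouk polynomial.
For $1\le m\le d-1$, put $b_m=(d-m)/(mK)$ and let $p_m$ be the smallest zero of $k_m(\,\cdot\,;b_m)$.
The \emph{critical exponent} is
\[
p_*=p_*(d,K)=\max_{1\le m\le d-1}p_m .
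\]
\end{definition}

We have $1<p_*<d$, and $p_*\to1$ as $K\to1$.
The number $p_1=dK/(K+d-1)$ is the exponent given by the classical radial examples, and it equals $p_*$ when $d\le3$.
In general $p_*$ may be larger. For instance, $p_*(9,2)=2$, while $p_1=9/5$.

\begin{theorem}\label{thm-cz}
\begin{enumerate}[(i)]
\item
Let $p_*<p\le2$. Then \eqref{eq-cz} holds for every measurable $A:\bR^d\to\cA_K$, with $C=C(d,K,p)$.
Moreover, for $u\in C_c^\infty(\bR^d)$ and $\alpha>0$,
\begin{equation}\label{eq-weak}
\alpha\,\abs{\set{\abs{D^2u}>\alpha}}^{1/p_*}\le C(d,K)\,\norm{\cL u}_{L^{p_*,1}},
\end{equation}
where $\norm h_{L^{p_*,1}}=\int_0^\infty\abs{\set{\abs h>t}}^{1/p_*}\,dt$.
\item
Let $1<p\le p_*$. Then there is a measurable diagonal $A:\bR^d\to\cA_K$ for which \eqref{eq-cz} fails with every constant $C$.
\end{enumerate}
\end{theorem}

We shall see that $p_*<2$ exactly when \eqref{eq-cordes} holds throughout $\cA_K$.
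Thus, in every dimension, the Cordes condition gives the exact range of ellipticity ratios for which there is a $W^{2,2}$ estimate.

We next consider the equation
\begin{equation}\label{eq-nl}
F(D^2u,x)=g(x)\quad\text{in }B_4=B(0,4).
\end{equation}
We assume that $F(\cdot,x)$ is concave, that $F(0,x)=0$, and that
\[
\tr N\le F(M+N,x)-F(M,x)\le K\tr N\quad\text{whenever }N\ge0 .
\]
We regard $x\mapsto F(\cdot,x)$ as a function with values in the space normed by $\sup_{M\ne0}\abs{G(M)}/\abs M$, and we assume that this function and $g$ are continuous.

\begin{definition}
A function $f$ on $B_4$, scalar or vector valued, has \emph{$L^p$-Dini mean oscillation} if
\[
\int_0^1\frac{\omega_{f,p}(r)}r\,dr<\infty,\quad\text{where}\quad
\omega_{f,p}(r)=\sup_{x\in B_3}\Big(\fint_{B(x,r)}\abs{f-\bar f_{B(x,r)}}^p\Big)^{1/p}
\]
and $\bar f_{B(x,r)}$ is the average of $f$ over $B(x,r)$.
\end{definition}

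The case $p=1$ is the hypothesis of \cite{DK17}.
For concave equations, $C^2$ regularity is known under conditions of this kind with $p=d$; see Kovats \cite{Ko97} and Dong and Li \cite{DL19}, which go back to Caffarelli's method \cite{CC95}.
The optimal exponent lies strictly between $1$ and $d$.

\begin{theorem}\label{thm-c2}
\begin{enumerate}[(i)]
\item
Suppose that $F$ and $g$ have $L^p$-Dini mean oscillation for some $p>p_*$.
Then every viscosity solution $u\in C(B_4)$ of \eqref{eq-nl} belongs to $C^2(\overline{B_1})$.
\item
Let $F_0$ be the Bellman operator with constant coefficients
\begin{equation}\label{eq-F0}
F_0(M)=\sum_{l=1}^d\min\set{M_{ll},KM_{ll}} .
\end{equation}
There is $u\in\bigcap_{q<\infty}W^{2,q}(B_4)$ such that $g=F_0(D^2u)$ is continuous and has $L^{p_*}$-Dini mean oscillation, but $D^2u\notin L^\infty(B_1)$.
\end{enumerate}
\end{theorem}

Our third result is the sharp form of the reverse H\"older inequality of Fabes and Stroock \cite{FS84} for the adjoint operator $\cL^*u=\sum D_{ij}(a^{ij}u)$.
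We write $p_*'=p_*/(p_*-1)$.

\begin{theorem}\label{thm-adj}
\begin{enumerate}[(i)]
\item
Let $A:B_4\to\cA_K$ be measurable, and let $u\in L^1(B_4)$ be a nonnegative distributional solution of $\cL^*u=0$.
Then for every measurable $E\subset B_1$,
\[
\int_Eu\le C(d,K)\,\abs E^{1/p_*}\int_{B_4}u .
\]
In particular, $u$ belongs to weak $L^{p_*'}(B_1)$.
\item
Among such solutions, the ratio $\norm u_{L^{p_*'}(B_1)}/\norm u_{L^1(B_4)}$ is unbounded, even for smooth $A$.
\end{enumerate}
\end{theorem}

The closest earlier work is the recent paper of Chen, Trudinger, and Wang \cite{CTW26} on Pucci's conjecture.
They found the optimal exponent in the Aleksandrov maximum principle for $\cA_K$, and the zeros $p_m$ appear in their formula.
Hung and Wu \cite{HW26} gave another proof of Pucci's conjecture, in which ellipticity is measured by the trace, by means of $L^q$ estimates for the adjoint problem.
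A maximum estimate requires $p>d/2$.
For $d\ge4$, that excludes the whole range of Theorem \ref{thm-cz}(i).

The proofs use the integrand of \cite{CTW26}, its sign, and their combination of Morse inequalities with an obstacle argument.
We apply these on the torus and estimate the mean of the Hessian instead of the height of a function.
This removes the restriction $p>d/2$, and adding two integrands of different degrees lets us reach $p_*$ itself.
The result is a barrier (Lemma \ref{lem-barrier}), which we use where \cite{DK17} uses the weak type-$(1,1)$ estimate.
The counterexamples are built from the staircase laminates of \cite{CTW26} (see \cite{AFS08} for $d=2$), which we extend to arbitrary barycenters and levels with a bound on their cost.
We prove everything that we need from \cite{CTW26}.

\begin{remark}
We do not determine the range of \eqref{eq-cz} above $\max\set{2,p_*}$.
That appears to require a different method when $d\ge3$.
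\end{remark}

Section \ref{sec2} contains the proofs of part (i) of the three theorems, and Section \ref{sec3} the proofs of part (ii).
In Section \ref{sec4} we apply the results to the non-divergence analogue of Serrin's problem.

\section{Proof of main theorems}\label{sec2}
We write $X\lesssim Y$ if $X\le CY$, where, unless stated otherwise, $C$ depends only on $d$, $K$, and the exponents involved.
We put $Q=(0,1)^d$.
The eigenvalues of $M\in\Sym(d)$ are $\lambda_1\ge\dots\ge\lambda_d$, and we use the same symbol for a symmetric function of $\lambda$ and the corresponding function of $M$.
Pucci's minimal operator is
\[
\cP(M)=\min_{A\in\cA_K}\tr(AM)=\sum_{n=1}^d\min\set{\lambda_n,K\lambda_n}.
\]

\subsection{Preliminary lemmas}
Let $\sigma_k$ be the elementary symmetric functions and let $\Gamma_l=\set{\sigma_1>0,\dots,\sigma_l>0}$.
We recall the following facts; see \cite{CNS85,Wa09}.
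The closure $\overline\Gamma_l$ is a convex cone of matrices, it is stable under addition of nonnegative matrices, and $\sigma_l=0$ on $\partial\Gamma_l$.
Deleting an entry from $\lambda\in\overline\Gamma_l$ gives a vector in $\overline\Gamma_{l-1}$.
In particular,
\begin{equation}\label{eq-tail}
\lambda_l+\dots+\lambda_d\ge0\quad\text{on }\overline\Gamma_l .
\end{equation}

The polynomials $k_m=k_m(\,\cdot\,;b)$ are orthogonal for the weight $\binom dxb^{-x}$ on $\set{0,\dots,d}$. They satisfy $k_m(0)=1$ and
\begin{equation}\label{eq-rec}
(d-l)(k_{l+1}-k_l)+bl\,(k_{l-1}-k_l)=-(1+b)\,x\,k_l .
\end{equation}
Their zeros are simple, lie in $(0,d)$, and interlace.
There is an integer strictly between any two consecutive zeros of $k_m$.
See \cite[Sections 2.82, 3.3, 3.41]{Sz75} and \cite[Section 9.11]{KLS10}.

Let $\sinc x=\sin(\pi x)/(\pi x)$. For real $p$ and $\tau>0$, define
\[
S_p(\lambda;\tau)=\sum_{k=0}^d\sigma_k(\lambda)\,\tau^{p-k}\sinc(p-k).
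\]
Thus $S_p=\sigma_p$ for $p=0,1,\dots,d$.
By partial fractions, $\sum_k\binom nk\sinc(x-k)=\binom nx$, where the right-hand side is defined through the Gamma function.
If $\lambda$ has $d-m$ entries $1$ and $m$ entries $-b$, then
\[
\sum_k\sigma_k(\lambda)z^k=(1+z)^{d-m}(1-bz)^m=\sum_{l=0}^m\binom ml(-1-b)^lz^l(1+z)^{d-l}.
\]
For such $\lambda$ we therefore have
\begin{equation}\label{eq-two}
S_p(\lambda;1)=\sum_{l=0}^m\binom ml(-1-b)^l\binom{d-l}{p-l}=\binom dp\,k_m(p;b).
\end{equation}

\begin{lemma}\label{lem-cordes}
We have $p_*<2$ if and only if $(\tr A)^2>(d-1)\abs A^2$ for every $A\in\cA_K$.
\end{lemma}
\begin{proof}
Take $b=b_m$. By \eqref{eq-two}, $k_m(1)>0$.
Since consecutive zeros are separated by an integer, $p_m<2$ if and only if $k_m(2)<0$.
By \eqref{eq-two}, this means $\sigma_2(\lambda)<0$, which simplifies to
\begin{equation}\label{eq-vertex}
m(d-m)(K-1)^2<d-m+mK^2 .
\end{equation}
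On the other hand, the condition $\tr A>\sqrt{d-1}\,\abs A$ is convex in the eigenvalues, so it suffices to test it at the vertices of $[1,K]^d$.
At a vertex with $m$ entries $K$ it is exactly \eqref{eq-vertex}.
\end{proof}

In the rest of this subsection $i=\lfloor p_*\rfloor$, so that $1\le i\le d-1$.
For $p_*\le p<i+1$ and $\lambda\in\overline\Gamma_i$, put
\[
V_p(\lambda)=S_p(\lambda;\lambda_i)\ \text{ if }\lambda_i>0,\qquad V_p(\lambda)=0\ \text{ if }\lambda_i=0 .
\]
For noninteger $p$, this is a positive multiple of the integrand of \cite{CTW26}.
By \eqref{eq-tail}, $\abs{\lambda_n}\le d\lambda_i$ for $n\ge i$, and hence $\abs{V_p}\lesssim\abs\lambda^{i-1}\lambda_i^{p-i+1}$.
It follows that $V_p$ is continuous on $\overline\Gamma_i$.
It is homogeneous of degree $p$, it depends continuously on $p$, and $V_p(I)=\binom dp>0$.

Differentiating in $\tau$, we find
\begin{equation}\label{eq-dtau}
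\partial_\tau S_p(M;\tau)=(-1)^i\,\frac{\abs{\sin\pi p}}\pi\,\tau^{p-d-1}\det(\tau I-M).
\end{equation}
The right-hand side is nonnegative for $\lambda_{i+1}<\tau<\lambda_i$ and nonpositive for $\lambda_i<\tau<\lambda_{i-1}$, where $\lambda_0=\infty$.
Thus, for $\lambda\in\Gamma_i$,
\begin{equation}\label{eq-locmax}
S_p(\lambda;\tau)\le V_p(\lambda)\quad\text{if }\tau>0\text{ and }\lambda_{i+1}\le\tau\le\lambda_{i-1}.
\end{equation}

The next two lemmas are adapted from \cite{CTW26}.
For earlier uses of critical point counts in Hessian inequalities, see \cite{Sv92,Gu26}.

\begin{lemma}\label{lem-morse}
Let $p_*\le p<i+1$ and $c\ge0$. Let $\varphi\in C^{1,1}(\bR^d)$ be $\bZ^d$-periodic, and suppose that $M=cI+D^2\varphi\in\overline\Gamma_i$ a.e.
Then $\int_QV_p(M)\ge V_p(cI)$.
\end{lemma}
\begin{proof}
By continuity we may assume that $p>i$.
After mollifying $\varphi$ and increasing $c$ slightly, we may also assume that $\varphi$ is smooth, $c>0$, and $M\in\Gamma_i$ everywhere.
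Let $T$ be larger than $c$ and than all eigenvalues of $M$. By \eqref{eq-dtau},
\[
V_p(M)=S_p(M;T)+\frac{\abs{\sin\pi p}}\pi\int_0^TJ_\tau(M)\,\tau^{p-d-1}\,d\tau,
\]
where $J_\tau(M)=(-1)^{i-1}\det(\tau I-M)\,1_{\set{\lambda_i<\tau}}$.
The $\sigma_k$ are null Lagrangians, so $\int_QS_p(M;T)=S_p(cI;T)$.
It remains to show that $\int_QJ_\tau(M)\ge J_\tau(cI)$ for $\tau\ne c$.

Let $w=\frac12(\tau-c)\abs x^2-\varphi$, so that $D^2w=\tau I-M$.
For a.e. $y$, the function $w-y\cdot x$ has finitely many critical points in $\bR^d$, all nondegenerate.
Let $N_k(y)$ be the number of those with index $k$.
Since $Dw(x+z)=Dw(x)+(\tau-c)z$ for $z\in\bZ^d$, the area formula gives
\[
\int_QJ_\tau(M)\,dx=\int_{(\tau-c)Q}\ \sum_{k=0}^{i-1}(-1)^{i-1-k}N_k(y)\,dy .
\]
If $\tau>c$, then $w-y\cdot x$ is proper and bounded below.
The Morse inequalities \cite[\S5]{Mi63} give $\sum N_kt^k=1+(1+t)P(t)$ for a polynomial $P$ with nonnegative coefficients.
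Hence the last integrand is at least $(-1)^{i-1}$.
If $\tau<c$, the same inequalities for $y\cdot x-w$ give $\sum N_kt^k=t^d+(1+t)P(t)$ with another such $P$, and the integrand is nonnegative.
In both cases the integral is at least $J_\tau(cI)$.
\end{proof}

\begin{lemma}\label{lem-sign}
Let $p_*<p<i+1$. Then $V_p\le0$ on $\partial\Gamma_i$, and $V_p(\lambda)<0$ for every nonzero $\lambda\in\overline\Gamma_i$ with $\cP(\lambda)\le0$.
\end{lemma}
\begin{proof}
\emph{Step 1.}
Put $H(z)=\prod_n(1-z\lambda_n)$ and $T_l(z)=\sum_{k<l}\sigma_k(\lambda)(-z)^k$.
We claim that, in any dimension, if $\lambda\in\overline\Gamma_l$ and $\lambda_l>0$, then
\begin{equation}\label{eq-taylor}
(-1)^l(H-T_l)\ge0\ \text{ on }[0,1/\lambda_l],\qquad(-1)^{l-1}T_l>0\ \text{ on }(1/\lambda_l,\infty).
\end{equation}
For $0\le z<1/\lambda_1$, put $\mu_n=\lambda_n/(1-z\lambda_n)\ge\lambda_n$.
Then $(-1)^lH^{(l)}(z)=l!\,H(z)\sigma_l(\mu)\ge0$, and Taylor's formula gives the first inequality on $[0,1/\lambda_1]$.
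This settles $l=1$.
For $l\ge2$, let a tilde indicate that $\lambda_1$ has been deleted.
The rest of \eqref{eq-taylor} follows by induction from the identities
\begin{align*}
(-1)^l(H-T_l)&=(\lambda_1z-1)(-1)^{l-1}(\tilde H-\tilde T_{l-1})+\tilde\sigma_{l-1}z^{l-1},\\
(-1)^{l-1}T_l&=(\lambda_1z-1)(-1)^{l-2}\tilde T_{l-1}+\tilde\sigma_{l-1}z^{l-1}.
\end{align*}
Now let $\lambda\in\partial\Gamma_i$ and $\lambda_i>0$. Since $\sigma_i(\lambda)=0$, termwise integration and \eqref{eq-taylor} give
\[
\frac{\pi V_p(\lambda)}{\abs{\sin\pi p}}=\int_{1/\lambda_i}^\infty(-1)^iT_i\,\frac{dz}{z^{p+1}}-\int_0^{1/\lambda_i}(-1)^i(H-T_i)\,\frac{dz}{z^{p+1}}<0 .
\]
This proves the first assertion.

\emph{Step 2.}
Suppose that the closed cone $Z=\set{\lambda\in\overline\Gamma_i:\cP\le0,\ V_p\ge0}$ is not $\set0$.
A nonzero element of $Z$ has a negative entry, so $\lambda_i>0$ by \eqref{eq-tail}.
By Step 1, $Z\setminus\set0\subset\Gamma_i$, and hence $Z\cap\set{\sigma_1=1}$ is compact.
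Choose a maximizer $\lambda$ of $V_p$ on this set which has the largest $\sigma_2$ among all maximizers. Put $\tau=\lambda_i$.

Replace two distinct entries $a,a'$ by $a+t,a'-t$, and call the rearranged vector $\lambda(t)$.
At most one of $a,a'$ equals $\tau$, so $\lambda_{i+1}(t)\le\tau\le\lambda_{i-1}(t)$ for small $\abs t$.
The function $S_p(\cdot\,;\tau)$ is symmetric and affine in each entry.
By \eqref{eq-locmax}, there is thus a constant $\gamma$ such that
\[
V_p(\lambda(t))\ge S_p(\lambda(t);\tau)=V_p(\lambda)+\gamma\,\big(\sigma_2(\lambda(t))-\sigma_2(\lambda)\big).
\]
Moreover, $\sigma_2(\lambda(t))$ is strictly monotone near $t=0$.
Whether $\gamma$ vanishes or not, the choice of $\lambda$ shows that we cannot have $\cP(\lambda(t))\le0$ for all small $\abs t$.
That inequality does hold if $a,a'\ge0$, if $a,a'\le0$, or if $\cP(\lambda)<0$.
Therefore the nonnegative entries of $\lambda$ are equal, the negative entries are equal, and $\cP(\lambda)=0$.

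In other words, $\lambda/\tau$ has $d-m$ entries $1$ and $m$ entries $-b_m$ for some $1\le m\le d-1$.
Since $\lambda\in\Gamma_i$, \eqref{eq-two} shows that $k_m=k_m(\,\cdot\,;b_m)$ is positive at $0,1,\dots,i$.
Between $p_m$ and the next zero (or $\infty$, if $m=1$), $k_m$ is negative.
This interval contains an integer, which must be at least $i+1$.
Since $p_m<p<i+1$, we get $k_m(p)<0$.
By \eqref{eq-two}, $V_p(\lambda)<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-torus}
Let $c\ge0$, and let $\psi\in C^2(\bR^d)$ be $\bZ^d$-periodic with $f:=\cP(cI+D^2\psi)\le1$.
Then $c\lesssim\abs{Q\cap\set{f>0}}^{1/p_*}$.
\end{lemma}
\begin{proof}
Fix $p\in(p_*,i+1)$ and put
\[
\Phi=V_{p_*}+V_p,\qquad\Sigma=\overline\Gamma_i\cap\set{\cP\ge0}.
\]
By Lemma \ref{lem-sign} and continuity in the exponent, $\Phi(M)\le0$ if $M\in\Sigma$ and either $M\in\partial\Gamma_i$ or $\cP(M)=0$.
In particular, $\Phi\le0$ on $\partial\Sigma$.
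If $M\in\Sigma$, $\cP(M)\le1$, and $\abs M$ is large, then $M/\abs M$ is close to the compact set $\Sigma\cap\set{\cP=0,\ \abs M=1}$, on which $V_p<0$.
For such $M$ we have $\Phi(M)\le C\abs M^{p_*}-C^{-1}\abs M^p$. Hence
\begin{equation}\label{eq-Phi}
\Phi\le C\quad\text{on }\Sigma\cap\set{\cP\le1}.
\end{equation}

The closed convex cone $\Sigma$ contains all nonnegative matrices and lies in $\set{\tr\ge0}$.
It is therefore an intersection of half-spaces $\set{\tr(BM)\ge0}$ with $B$ positive definite.
Let $\cF$ be the set of continuous periodic functions $v\le\psi$ such that $\tr(B(cI+D^2v))\ge0$ in the sense of distributions for all these $B$.
It contains the constant $\min\psi$, and it is closed under maxima, averages, and uniform limits.
Let $\varphi=\sup\cF$.

If $v\in\cF$, then $v(\cdot+h)-\norm{D\psi}_\infty\abs h\in\cF$. So $\varphi$ is Lipschitz, and then $\varphi\in\cF$ by compactness of the torus.
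Likewise
\[
\tfrac12\big(\varphi(\cdot+h)+\varphi(\cdot-h)\big)-\norm{D^2\psi}_\infty\abs h^2\in\cF,
\]
so $\varphi$ is semiconcave.
Since $\Delta\varphi\ge-cd$, it follows that $\varphi\in C^{1,1}$, and $M=cI+D^2\varphi\in\Sigma$ a.e.

We claim that $M\in\partial\Sigma$ a.e. on $\set{\varphi<\psi}$.
If not, there is a point $x_0$ of this set at which $\varphi$ has a second order Taylor polynomial $P$ with $cI+D^2P$ in the interior of $\Sigma$.
Choose $\varepsilon$ small and then $r$ small, and replace $\varphi$ in $B(x_0,r)$ by
\[
\max\set{\varphi,\ P+\varepsilon(r^2-2\abs{x-x_0}^2)}.
\]
Repeating this periodically gives an element of $\cF$ that exceeds $\varphi$ at $x_0$, which is impossible.

Thus $\Phi(M)\le0$ a.e. on $\set{\varphi<\psi}$.
On $\set{\varphi=\psi}$ we have $D^2\varphi=D^2\psi$ a.e., so $\cP(M)=f$ there, and $\Phi(M)\le C1_{\set{f>0}}$ by \eqref{eq-Phi}.
Lemma \ref{lem-morse} now yields
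\[
\binom d{p_*}c^{p_*}\le\Phi(cI)\le\int_Q\Phi(M)\le C\abs{Q\cap\set{f>0}}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-barrier}
For every compact $E\subset B_1$ of positive measure, there is $\varphi\in C^2(\overline{B_4})$ such that $\varphi\le0$, $\cP(D^2\varphi)\ge1_E$, and
\[
\norm\varphi_{L^1(B_4)}+\norm\varphi_{C^1(B_3\setminus B_2)}\lesssim\abs E^{1/p_*}.
\]
\end{lemma}
\begin{proof}
Take $f\in C_c^\infty(B_1)$ with $1_E\le f\le1$ and $\abs{\set{f>0}}\le2\abs E$, and extend it with period $10$ in each variable.
For every $c\in\bR$, the cell problem $\cP(cI+D^2\psi)=f+\mu(c)$ has a periodic solution for a unique constant $\mu(c)$.
The function $\mu$ is continuous and maps $\bR$ onto $\bR$ \cite{Ev92}, and $\psi\in C^2$ by \cite[Theorems 6.6 and 8.1]{CC95}.
Choose $c$ with $\mu(c)=0$, and normalize $\max\psi=0$.
Evaluating the equation at a maximum point gives $c\ge0$.
By Lemma \ref{lem-torus} and scaling, $c\lesssim\abs E^{1/p_*}$.

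Since $\tr M\ge\cP(M)$, we have $\Delta\psi\ge-cd$.
The mean value inequality around a maximum point then gives $\norm\psi_{L^1(B_4)}\lesssim c$.
Put $\varphi=\psi+\frac c2(\abs x^2-16)$.
In $B_4$ we have $\varphi\le0$ and $\cP(D^2\varphi)=f$, and $f$ vanishes in $B_4\setminus B_1$.
The $C^1$ bound follows from the Harnack inequality and the interior gradient estimate \cite[Theorem 4.3 and Corollary 5.7]{CC95}.
\end{proof}

\begin{lemma}\label{lem-dirichlet}
Let $1\le\rho\le4$, and let $A:B_\rho\to\cA_K$ be measurable.
Suppose that $w\in C(\overline{B_\rho})\cap W^{2,d}_{loc}(B_\rho)$ vanishes on $\partial B_\rho$, and that $h=\cL w\in L^d(B_\rho)$ vanishes outside $B_1$. Then
\[
\norm w_{L^1(B_\rho)}+\norm w_{L^\infty(B_\rho\cap B_3\setminus B_2)}\lesssim\norm h_{L^{p_*,1}} .
\]
In particular, $\norm w_{L^1(B_\rho)}\lesssim\norm h_{L^p(B_1)}$ for every $p>p_*$.
\end{lemma}
\begin{proof}
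Let $\varepsilon>0$. By the layer cake formula and inner regularity, there are finitely many $a_n>0$ and compact sets $E_n\subset B_1$ of positive measure such that
\[
\Big\lVert\abs h-\sum a_n1_{E_n}\Big\rVert_{L^d}\le\varepsilon,\qquad\sum a_n\abs{E_n}^{1/p_*}\le\norm h_{L^{p_*,1}} .
\]
Let $\varphi_n$ be the barrier for $E_n$, and put $\varphi=\sum a_n\varphi_n$.
Then $\cL(\varphi\pm w)\ge\sum a_n1_{E_n}-\abs h$ in $B_\rho$, and $\varphi\pm w\le0$ on $\partial B_\rho$.
The Aleksandrov maximum principle \cite[Theorem 9.1]{GT} gives $\abs w\le-\varphi+C\varepsilon$.
Now use Lemma \ref{lem-barrier} and let $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-cz}(i)}
By mollification we may assume that $A$ is smooth.
Put $\gamma=\tr A/\abs A^2$.
Since $\abs{I-\gamma A}^2=d-(\tr A)^2/\abs A^2$, Lemma \ref{lem-cordes} gives $\sup\abs{I-\gamma A}\le\kappa(d,K)<1$.
The operator $D^2\Delta^{-1}$ is an isometry on $L^2(\bR^d)$, so $T=\gamma\tr(AD^2\Delta^{-1})$ is invertible on $L^2$.
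Define
\[
Rh=D^2\Delta^{-1}T^{-1}(\gamma h).
\]
Then $R$ is bounded on $L^2$, and $R\cL v=D^2v$ for every compactly supported $v\in W^{2,2}$.
The usual localization gives the interior $W^{2,2}$ estimate, with a constant depending only on $d$ and $K$.

We claim that if $\abs h\le1_E$ and $\abs E<\infty$, then
\begin{equation}\label{eq-restricted}
\abs{\set{\abs{Rh}>\alpha}}\lesssim\alpha^{-p_*}\abs E .
\end{equation}
For $\alpha\ge1$ this follows from the $L^2$ bound.
For $\alpha<1$ we use a Calder\'on--Zygmund decomposition in which, in the spirit of \cite{BK03}, the averages are replaced by quantities adapted to the operator.

Let $O$ be the open set where the uncentered maximal function of $1_E$ exceeds $\alpha^{p_*}$.
It contains almost every point of $E$, and $\abs O\lesssim\alpha^{-p_*}\abs E$.
Take a Whitney cover of $O$ by balls $B^n$ of radii $r_n$, so that the balls $4B^n$ lie in $O$ and have bounded overlap, while a fixed dilate of each $B^n$ meets $\bR^d\setminus O$.
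Then $\abs{E\cap B^n}\lesssim\alpha^{p_*}\abs{B^n}$.
Write $h=\sum h_n$, where the $h_n$ are the restrictions of $h$ to disjoint subsets of the $B^n$, and solve
\[
\cL w_n=h_n\ \text{ in }4B^n,\qquad w_n=0\ \text{ on }\partial(4B^n).
\]
By Lemma \ref{lem-dirichlet} and scaling, $\abs{w_n}\lesssim\alpha r_n^2$ in $3B^n\setminus2B^n$. In this annulus $\cL w_n=0$.
Let $\eta_n$ be a standard cutoff function, equal to $1$ on $\frac73B^n$ and supported in $\frac83B^n$. Then
\[
\cL(\eta_nw_n)=h_n-g_n,\qquad g_n=-2AD\eta_n\cdot Dw_n-w_n\cL\eta_n ,
\]
and the interior estimate gives $\norm{g_n}_{L^2}^2\lesssim\alpha^2\abs{B^n}$.
By bounded overlap, $g=\sum g_n$ converges in $L^2$ and $\norm g_{L^2}^2\lesssim\alpha^2\abs O$.
Each function $R(h_n-g_n)=D^2(\eta_nw_n)$ vanishes outside $O$, so $Rh=Rg$ there. Hence
\[
\abs{\set{\abs{Rh}>\alpha}}\le\abs O+\alpha^{-2}\norm{Rg}_{L^2}^2\lesssim\abs O,
\]
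and \eqref{eq-restricted} follows.

Since $p_*>1$, the space weak $L^{p_*}$ is normable.
Decomposing $h=\cL u$ according to the sets $\set{2^{n-1}<\abs h\le2^n}$, we obtain \eqref{eq-weak} from \eqref{eq-restricted}.
Finally, Marcinkiewicz interpolation between \eqref{eq-restricted} and the $L^2$ bound shows that $R$ is bounded on $L^p$ for $p_*<p\le2$. \qed

\subsection{Proof of Theorem \ref{thm-c2}(i)}
In this proof the constants may also depend on $\sup_{B_3}\abs g$.
Put $\omega=\omega_{F,p}+\omega_{g,p}$, and choose $s\in(p_*,p)$ and $q>d$ with $1/p+1/q\le1/s$.
For $\bar x\in B_2$ and $0<r\le r_0\le\frac12$, let
\[
\phi(r)=r^{-2}\min_P\fint_{B(\bar x,r)}\abs{u-P},
\]
where $P$ ranges over polynomials of degree at most two, and let $P_r$ be a minimizer.
The radius $r_0$ will be small and independent of $\bar x$.

Since $F$ is concave in $M$ and continuous in $x$, Caffarelli's theorem \cite[Theorem 7.1]{CC95} shows that $u\in W^{2,q}_{loc}$, and the equation holds a.e.
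We apply that theorem and the local maximum principle \cite[Theorem 4.8]{CC95} to $u$ minus the affine part of $P_r$ at $\bar x$.
With $B=B(\bar x,r/2)$ and $r_0$ small, this gives
\begin{equation}\label{eq-w2q}
\Big(\fint_B\abs{D^2u}^q\Big)^{1/q}\lesssim1+\phi(r)+\abs{D^2P_r}.
\end{equation}

Let $\bar F$ and $\bar g$ be the averages of $F$ and $g$ over $B(\bar x,r)$.
The operator $\bar F$ is concave and has the same ellipticity constants as $F$.
Write $u=v+w$, where $v\in C^2(B)\cap C(\overline B)$ solves $\bar F(D^2v)=\bar g$ in $B$ with $v=u$ on $\partial B$; see \cite[Chapter 9]{CC95}.
By ellipticity, there is a measurable $A:B\to\cA_K$ such that
\[
\tr(AD^2w)=\bar F(D^2u)-\bar F(D^2v)=\bar F(D^2u)-F(D^2u,x)+g-\bar g .
\]
Lemma \ref{lem-dirichlet} with exponent $s$, H\"older's inequality, and \eqref{eq-w2q} yield
\begin{equation}\label{eq-w}
r^{-2}\fint_B\abs w\lesssim\omega(r)\big(1+\phi(r)+\abs{D^2P_r}\big).
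\end{equation}

Next we show that, for some $\beta=\beta(d,K)>0$,
\begin{equation}\label{eq-v}
r^{2+\beta}[D^2v]_{C^\beta(B(\bar x,r/4))}\lesssim\fint_B\abs{v-P_r}.
\end{equation}
Choose $a\in\bR$ with $\bar F(D^2P_r+aI)=\bar g$.
Then $z=v-P_r-\frac a2\abs{x-\bar x}^2$ solves a concave equation $G(D^2z)=0$ with $G(0)=0$.
By the Evans--Krylov theorem and the local maximum principle, the left-hand side of \eqref{eq-v} is at most $C\fint_B\abs z$.
It remains to note that $r^2\abs a\lesssim\fint_B\abs{v-P_r}$.
Otherwise, after scaling, a sequence of functions $z/a$ would converge to $-\frac12\abs x^2$ in $L^1(B_1)$.
The convergence would be locally uniform by the Krylov--Safonov estimate, and this contradicts the maximum principle.

For $0<\kappa\le\frac14$, we compare $u$ with the Taylor polynomial of $v$ at $\bar x$. By \eqref{eq-w} and \eqref{eq-v},
\[
\phi(\kappa r)\le C\kappa^\beta\phi(r)+C\kappa^{-d-2}\omega(r)\big(1+\phi(r)+\abs{D^2P_r}\big).
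\]
Fix $\kappa$ with $C\kappa^\beta\le\frac14$.
Put $r_n=\kappa^nr_0$, $\phi_n=\phi(r_n)$, $\omega_n=\omega(r_n)$, and $H_n=D^2P_{r_n}$.
Since $\omega(r)\lesssim\omega(t)$ for $r\le t\le2r$, we have $\sum\omega_n\lesssim\int_0^{2r_0}\omega(t)\,dt/t$, which is small when $r_0$ is small. Hence
\begin{equation}\label{eq-iter}
\phi_{n+1}\le\tfrac12\phi_n+C\omega_n(1+\abs{H_n}),\qquad\abs{H_{n+1}-H_n}\le C\phi_n ,
\end{equation}
where the second inequality follows from the equivalence of norms on quadratic polynomials.
Summing these inequalities, we get
\[
\abs{H_{n+1}}\le\abs{H_0}+C\phi_0+C\Big(\sum_l\omega_l\Big)\Big(1+\max_{l\le n}\abs{H_l}\Big).
\]
Fix $r_0$ so that $C\sum\omega_l\le\frac12$.
Since $\abs{H_0}+\phi_0\lesssim r_0^{-2}\sup_{B_3}\abs u$, the $H_n$ are bounded uniformly in $n$ and $\bar x$.
By \eqref{eq-iter}, $\phi_n$ is then at most a fixed multiple of the summable sequence $2^{-n}+\sum_{l<n}2^{l-n}\omega_l$.
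Thus $H_n$ converges uniformly in $\bar x\in B_2$.

Let $u_n$ be the mollification of $u$ at scale $r_n$.
Then $\abs{D^2u_n(\bar x)-H_n}\lesssim\phi_n$.
Therefore $D^2u_n$ converges uniformly in $B_2$, and $u\in C^2(B_2)$. \qed

\subsection{Proof of Theorem \ref{thm-adj}(i)}
We may assume that $E$ is compact and has positive measure.
Let $\varphi$ be given by Lemma \ref{lem-barrier}, and let $\eta\in C_c^\infty(B_3)$ be nonnegative and equal to $1$ on $B_2$.
Then $\eta\varphi\in C_c^2(B_4)$ and $\cL(\eta\varphi)\ge1_E-C\abs E^{1/p_*}$.
Since $u\ge0$ and $\int u\,\cL(\eta\varphi)=0$, the estimate follows. \qed

\section{Optimality of the exponent}\label{sec3}
All the counterexamples come from the following lemma, in which $F_0$ is the operator \eqref{eq-F0}.
The underlying birth--death chain and the perturbation used at the endpoint are those of \cite{CTW26}.

\begin{lemma}\label{lem-laminate}
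Let $1<p\le p_*$, $M\in\Sym(d)$, $s\le F_0(M)$, and $\delta>0$.
There is $\psi\in C_c^\infty(Q)$ such that
\begin{equation}\label{eq-error}
\norm{F_0(M+D^2\psi)-s}_{L^p(Q)}\le\delta .
\end{equation}
If $p<p_*$, we can also require that
\begin{equation}\label{eq-cost}
\int_Q\abs{D^2\psi}^p\le\frac C{p_*-p}\,(F_0(M)-s)\,(\abs M+\abs s)^{p-1},
\end{equation}
where $C=C(d,K)$ is locally bounded in $K\in(1,\infty)$.
\end{lemma}
\begin{proof}
By a \emph{splitting} we mean the replacement of a point mass at a matrix by two point masses with the same total mass and barycenter, at matrices that differ in one diagonal entry only.
If $\nu$ is obtained from the unit mass at $M$ by finitely many splittings, and $\Psi\ge0$ is continuous, then
\begin{equation}\label{eq-realize}
\inf_{\psi\in C_c^\infty(Q)}\int_Q\Psi(M+D^2\psi)\le\int\Psi\,d\nu .
\end{equation}
This is standard; cf. \cite{MS03,AFS08}.
One splitting is realized, with bounded Hessian and up to a set of small measure, by $\varepsilon^2\eta(x)\chi(x_l/\varepsilon)$, where $\eta$ is a cutoff function and $\chi$ is a smooth periodic function whose second derivative is nearly two-valued.
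One then repeats this on small cubes where the Hessian is constant.

\emph{Step 1: the measures.}
Assume that $p<p_*$ and, without loss of generality, that $s<F_0(M)$.
Put $R=\abs M+\abs s$ and $\theta=(F_0(M)-s)/R\lesssim1$.
Fix $m$ with $p_m=p_*$, and put $b=b_m$.
Every matrix in the construction will be either \emph{stopped}, meaning that $F_0=s$, or \emph{live}, meaning that $F_0>s$.
Only live matrices are split.

First split $M$ into $M+Re_1\otimes e_1$ and a stopped matrix $M-\rho e_1\otimes e_1$.
Since $\rho\le\theta R$, the live mass is at most $\theta$.
For a matrix $N$ we use the coordinates $y_j=N_{jj}+\abs s$.
Let $t_n=(1+h)^nt_0$, where $h\in(0,1)$ is small and $t_0=CR$ is so large that the coordinates of the live matrix lie in $(-bt_0,t_0)$.

In round $n=0,1,\dots$, we take $j=1,\dots,d$ in turn and split the coordinate $y_j$ of each live matrix into $-bt_n$ and $t_n$.
If the lower value would give $F_0\le s$, we replace it by the value at which $F_0=s$.
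This replacement can only decrease the mass sent to $t_n$.

Suppose that a matrix has $l$ coordinates $-bt_n$ and $d-l$ coordinates $t_n$. Then
\[
F_0\le t_n(d-l-Kbl)-d\abs s ,
\]
which is at most $s$ if $l\ge m$.
So after each round the live matrices are of this form with $l<m$.

\emph{Step 2: decay of the live mass.}
Put $v(l)=k_l(p_*;b)$ for $l\le m$ and $v(l)=0$ for $l>m$.
Then $v(m)=0$, and $v(l)>0$ for $l<m$ by interlacing.
If there were no stopping, a round with $n\ge1$ would change the signs of the coordinates independently.
The probability of a change would be $h/((1+h)(1+b))$ for a positive coordinate, and $b$ times this for a negative one.
By \eqref{eq-rec}, starting from $l<m$, the mean of $v$ after such a round would be
\[
\big(1-p_*h+O(h^2)\big)v(l)\le(1+h)^{-q}v(l),\qquad q=\tfrac12(p+p_*),
\]
provided that $h$ is small.
Stopping only decreases the mass of each live matrix.
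Hence the live mass after round $n$ is at most $C\theta(1+h)^{-nq}$.

Let $\nu_n$ be the measure after round $n$. It is supported where $\abs{N-M}\le Ct_n$. Therefore
\[
\int\abs{F_0-s}^p\,d\nu_n\le C\theta R^p(1+h)^{n(p-q)}\to0,
\]
and, since the mass that moves in round $l+1$ is live after round $l$,
\[
\int\abs{N-M}^p\,d\nu_n\le\rho^p+C\theta t_0^p+C\theta\sum_{l\ge0}(t_{l+1}^p-t_l^p)(1+h)^{-lq}\le\frac{C\theta R^p}{p_*-p}.
\]
We obtain \eqref{eq-error} and \eqref{eq-cost} by applying \eqref{eq-realize} to $\Psi(N)=\Lambda\abs{F_0(N)-s}^p+\abs{N-M}^p$, taking first $\Lambda$ and then $n$ large.
For each $m$, the numbers $b_m$ and $k_l(p_m;b_m)$, $l<m$, are positive and continuous in $K$. So $C$ is locally bounded.

\emph{Step 3: the case $p=p_*$.}
Let $\xi=\xi(b)$ be the smallest zero of $k_m(\,\cdot\,;b)$, and write $k_m=(x-\xi)r$ and $W=\binom dxb^{-x}$.
We differentiate the identity $\sum_x(x-\xi)r^2W=0$ in $b$.
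Using the orthogonality of $k_m$ to polynomials of lower degree, we find
\[
\xi'(b)=-\frac{\sum_xk_m^2W}{b\sum_xr^2W}<0 .
\]
Consequently $p_*(d,K+\varepsilon)\ge p+c\varepsilon$ for small $\varepsilon>0$, with $c>0$.
Let $F_\varepsilon$ be the operator \eqref{eq-F0} with $K+\varepsilon$ in place of $K$.
Apply the case already proved to $F_\varepsilon$, with level $\min\set{s,F_\varepsilon(M)}$ and error $\varepsilon$.
Since $\abs{F_0(N)-F_\varepsilon(N)}\lesssim\varepsilon\abs N$, the bound \eqref{eq-cost} shows that the left-hand side of \eqref{eq-error} is $O(\varepsilon^{1-1/p})$.
This tends to zero with $\varepsilon$.
\end{proof}

Put $G(M)=\max\set{F_0(M),F_0(-M),0}$.
This is the minimum of $\abs{\tr(AM)}$ over diagonal $A\in\cA_K$, and a minimizer can be chosen measurably in $M$.
In particular, $G(M)\le\abs{F_0(\pm M)}$.

\begin{lemma}\label{lem-patch}
Let $1<p\le p_*$, $P\in C_c^\infty(Q)$, and $\delta>0$.
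There is $u\in C_c^\infty(Q)$ with $\norm{u-P}_{C^1}+\norm{G(D^2u)}_{L^p}\le\delta$.
If $p<p_*$, we can also require that
\[
\norm{D^2(u-P)}_{L^p}^p\le C\norm{G(D^2P)}_{L^p}\norm{D^2P}_{L^p}^{p-1}+\delta .
\]
\end{lemma}
\begin{proof}
Divide $Q$ into cubes $z+\varepsilon Q$, and put $M_z=D^2P(z)$.
If $F_0(M_z)>0$, let $\psi_z$ be given by Lemma \ref{lem-laminate} for $M_z$, with $s=0$ and error $\delta/4$.
If $F_0(-M_z)>0$, let $-\psi_z$ be given by that lemma for $-M_z$.
Otherwise let $\psi_z=0$. Define
\begin{equation}\label{eq-patch}
u(x)=P(x)+\sum_z\varepsilon^2\psi_z\big((x-z)/\varepsilon\big).
\end{equation}
For small $\varepsilon$, the integral bounds follow from \eqref{eq-error}, \eqref{eq-cost}, the uniform continuity of $D^2P$, and H\"older's inequality.
Replacing each $\psi_z$ by $n^d$ translates of $n^{-2}\psi_z(nx)$ does not change the distribution of its Hessian, and makes $\norm{u-P}_{C^1}$ as small as we wish.
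\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cz}(ii)]
Fix $P\ne0$, and let $u_n$ be given by Lemma \ref{lem-patch} with $\delta=1/n$.
Since $u_n\to P$ in $C^1$, we have $\liminf\norm{D^2u_n}_{L^p}>0$.
Translate the $u_n$ to disjoint cubes, and choose $A$ on the $n$th cube so that $\abs{\cL u_n}=G(D^2u_n)$.
Then $\norm{\cL u_n}_{L^p}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-c2}(ii)]
The construction exploits the fact that $F_0$ does not involve $D_{12}u$.
Let $p=p_*$, and let $[g]=\int_0^\infty\omega_{g,p}(r)\,dr/r$, where the supremum defining $\omega_{g,p}$ is now taken over $x\in\bR^d$.
This seminorm is invariant under translations and dilations.

Take $\zeta\in C_c^\infty(B_{1/2})$ equal to $1$ near the origin, and put
\[
P_N(x)=x_1x_2\sum_{n=0}^{N-1}\zeta(2^nx).
\]
Then $D_{12}P_N(0)=N$.
Each $D_{ll}(x_1x_2\zeta)$ is supported in a fixed annulus.
Hence $D_{ll}P_N$ is bounded independently of $N$ and has Lipschitz constant at most $C2^N$.
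We can therefore fix $s\in C_c^\infty(B_1)$ with $s\le F_0(D^2P_N)$ for all $N$.

Let $0<\delta<1$.
The vectors $(D_{11}P_N,\dots,D_{dd}P_N,s)$ stay in a fixed compact set.
By Lemma \ref{lem-laminate}, there is a finite subset of $C_c^\infty(Q)$, independent of $N$, which contains for every $z$ a function $\psi_z$ with
\[
\norm{F_0(D^2P_N(z)+D^2\psi_z)-s(z)}_{L^p(Q)}\le\delta .
\]
Divide $(-1,1)^d$ into cubes $z+\varepsilon Q$ with $\varepsilon=4^{-N}$.
Define $u_N$ by \eqref{eq-patch} with $P=P_N$, and put $g_N=F_0(D^2u_N)$.
Since the origin is a vertex of the grid, $D_{12}u_N(0)=N$.

The function $g_N$ is bounded by a constant $C_\delta$ and has Lipschitz constant at most $C_\delta/\varepsilon$.
For large $N$, the $L^p$ average of $g_N-s$ over each cube of the grid is at most $2\delta$. Therefore
\[
\omega_{g_N,p}(r)\lesssim
\begin{cases}
C_\delta\,r/\varepsilon,&r\le\varepsilon,\\
\delta+r,&\varepsilon\le r\le1,\\
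r^{-d/p},&r\ge1,
\end{cases}
\]
and so $\sup\abs{g_N}+[g_N]\lesssim C_\delta+\delta N$.

Take $\delta$ small, then $N$ large, and multiply $u_N$ by a positive constant.
For each $n$ this produces $U_n\in C_c^\infty(\bR^d)$ such that $h_n=F_0(D^2U_n)$ satisfies
\[
\sup\abs{D^2U_n}\ge n,\qquad\sup\abs{h_n}+[h_n]\le2^{-n}.
\]
These bounds are preserved when $U_n$ is replaced by $r_n^2U_n((x-x_n)/r_n)$.
We may thus assume that the $U_n$ have disjoint supports in $B_{1/2}$ and that $\norm{U_n}_{W^{2,n}}\le2^{-n}$.
Then $u=\sum U_n$ and $g=\sum h_n$ have the required properties.
Being a $W^{2,d}$ solution, $u$ is also a viscosity solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-adj}(ii)]
Apply Lemma \ref{lem-laminate} with $M=I$, $s=0$, and $p=p_*$, and extend $\psi$ periodically.
Mollifying the diagonal matrix field at which the minimum in $F_0(I+D^2\psi)$ is attained, we get a smooth periodic $A$ with $\norm{\tr A+\cL\psi}_{L^{p_*}(Q)}\le2\delta$.
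Let $u>0$ be the periodic solution of $\cL^*u=0$ with $\int_Qu=1$. Then
\[
d\le\int_Qu\tr A=\int_Qu\,(\tr A+\cL\psi)\le2\delta\norm u_{L^{p_*'}(Q)} .
\]
It remains to dilate so that $B_1$ contains a period cell, and to let $\delta\to0$.
\end{proof}

\section{An application}\label{sec4}
Serrin \cite{Se64} showed that divergence form equations with measurable coefficients have solutions of low integrability that escape the usual regularity theory.
Such solutions do not exist when the coefficients are Dini continuous \cite{Br08}.
For non-divergence form equations, $W^{2,1}$ solutions are regular when the coefficients are Dini continuous \cite{EM17} or have Dini mean oscillation \cite{DK17}.
For measurable coefficients, the Krylov--Safonov theory is classically stated for $W^{2,d}$ solutions, and the extension in \cite{CTW26} requires, among other things, that $p>d/2$.
The threshold turns out to be $p_*$.

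\begin{corollary}
\begin{enumerate}[(i)]
\item
Let $p>p_*$, let $A:B_4\to\cA_K$ be measurable, and let $u\in W^{2,p}(B_4)$ satisfy $\cL u=g\in L^d(B_4)$ a.e. Then
\[
\norm u_{C^\beta(\overline{B_1})}\le C\big(\norm u_{L^1(B_4)}+\norm g_{L^d(B_4)}\big),
\]
where $\beta>0$ and $C$ depend only on $d$ and $K$.
If $g=0$, then $u$ obeys the strong maximum principle.
If $p_*<2$, then $u\in W^{2,2}(B_1)$.
\item
Let $1\le p<p_*$.
There are a measurable diagonal $A:\bR^d\to\cA_K$ and a nonzero compactly supported $u\in W^{2,p}\cap C^1$ such that $\cL u=0$ a.e.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) We may assume that $p\le d$.
Let $u_n$ and $A_n$ be mollifications of $u$ and $A$, and let $\cL_n$ be the operator with coefficients $A_n$.
Then $h_n=\cL_nu_n-g$ belongs to $L^d(B_3)$ and tends to zero in $L^p(B_3)$.
Let $w_n\in W^{2,d}(B_3)$ solve $\cL_nw_n=h_n$ with zero boundary values.
By Lemma \ref{lem-dirichlet} and scaling, $w_n\to0$ in $L^1(B_3)$.

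The functions $v_n=u_n-w_n\in W^{2,d}(B_3)$ solve $\cL_nv_n=g$ and converge to $u$ in $L^1(B_3)$.
They satisfy the local maximum principle, the H\"older estimate, and the Harnack inequality with uniform constants \cite[Theorem 9.20, Corollaries 9.24 and 9.25]{GT}.
If $p_*<2$, they also satisfy the interior $W^{2,2}$ estimate.
The convergence is therefore locally uniform, and all these estimates pass to $u$.
The same argument applies in any smaller ball, so the Harnack inequality gives the strong maximum principle.

(ii) We may assume that $p>1$.
Starting from a nonzero $u_0\in C_c^\infty(Q)$, let $u_n$ be obtained from $u_{n-1}$ by Lemma \ref{lem-patch} with $\delta_n=2^{-n-1}\norm{u_0}_{C^1}$.
Then $u_n$ converges in $C^1$ to a nonzero function $u$, and for $n\ge1$,
\[
\norm{D^2(u_{n+1}-u_n)}_{L^p}\lesssim\delta_n^{1/p}\big(1+\norm{D^2u_n}_{L^p}\big).
\]
Since $\sum\delta_n^{1/p}<\infty$, the norms $\norm{D^2u_n}_{L^p}$ are bounded, and consequently $u_n\to u$ in $W^{2,p}$.
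Thus $G(D^2u)=0$ a.e., which means that $\cL u=0$ for a suitable diagonal $A$.
\end{proof}

The corollary leaves the borderline case $p=p_*$ open.

\end{document}
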